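\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\la{\langle}
\def\ra{\rangle}
\def\f{\varphi}
\def\dd{\mathfrak d}
\def\m{\mathfrak m}
\def\kk{\mathfrak k}
\def\q{\mathfrak q}
\def\prf{{\it Proof.\ }}
\def\ctd{\hfill$\Box$}
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}[lem]{Conjecture}
\numberwithin{equation}{section}

\title{Simple Jordan superalgebras of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the infinite dimensional simple Jordan superalgebras of characteristic $p>2$. A central simple one over an algebraically closed field is Hermitian, a superalgebra of a superform, a Kantor double, a Cheng--Kac superalgebra, or a Kaplansky superalgebra $V_{1/2}(Z,d)$. No unit, grading, topology or polynomial identity is assumed. Together with the finite dimensional classification, this proves the conjecture of Cantarini and Kac for $p>3$, once the last family is added to the conjectured list.
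\end{abstract}

\section{Definitions, examples, and results}

The ground field $F$ has characteristic $\neq2$. Subspaces and ideals of superalgebras are graded.

Let $G=G_{\bar0}+G_{\bar1}$ be the Grassmann algebra on countably many generators. A superalgebra $J=A+M$, with even part $A$ and odd part $M$, is a {\em Jordan superalgebra} if $G(J)=A\otimes G_{\bar0}+M\otimes G_{\bar1}$ is a Jordan algebra. For $x,y\in M$ we also write $[x,y]$ for $xy$. The centroid of a simple superalgebra is a field, and the superalgebra is {\em central} if this field is $F$. Central simplicity survives extensions of $F$.

\smallskip
{\bf Example 1.} An associative superalgebra $R$ gives the Jordan superalgebra $R^{(+)}$, with product $a\circ b=\frac12(ab+(-1)^{|a||b|}ba)$. The fixed elements of a superinvolution $*$ form a subsuperalgebra $H(R,*)$. We call these superalgebras {\em Hermitian}.

\smallskip
{\bf Example 2.} An even supersymmetric form on a superspace $V$ gives the {\em superalgebra of a superform} $J(V)=F1+V$, where $uv=(u,v)1$.

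\smallskip
{\bf Example 3.} Let $P$ be an associative commutative superalgebra with a bracket, and let $v$ be an odd symbol. The {\em Kantor double} $Kan(P)=P+vP$ is an associative $P$-module with $(va)(vb)=(-1)^{|a|}[a,b]$. The bracket is called Jordan if $Kan(P)$ is a Jordan superalgebra.

\smallskip
{\bf Example 4.} Let $Z$ be a unital associative commutative algebra with a derivation $d:f\mapsto f'$. The {\em Cheng--Kac superalgebra} $JCK(Z,d)$ is a free $Z$-module with even basis $1,w_1,w_2,w_3$ and odd basis $x,x_1,x_2,x_3$. Its other products are
\begin{gather*}
(fw_i)(gw_j)=\delta_{ij}fg,\quad (fx)(gw_j)=fg'x_j,\quad (fx_i)(gw_j)=\sqrt{-1}\sum_k\varepsilon_{ijk}fg\,x_k,\\
[fx,gx]=f'g-fg',\qquad [fx_i,gx]=fg\,w_i,\qquad [fx_i,gx_j]=0,
\end{gather*}
where $\varepsilon_{ijk}$ is the alternating symbol (see \cite{MZ,CK}).

\smallskip
{\bf Example 5.} For the same $(Z,d)$, the {\em Kaplansky superalgebra} $V_{1/2}(Z,d)=Z+Zx$ has the products $f(gx)=\frac12(fg)x$ and $[fx,gx]=f'g-fg'$. It has no unit (see \cite{Z5,KMZ,CK}).

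\smallskip
The finite dimensional simple Jordan superalgebras were found by Kac \cite{Kac} and Kantor \cite{Kan} in characteristic zero. Positive characteristic was treated by Racine and Zelmanov \cite{RZ}, Mart\'\i nez and Zelmanov \cite{MZ}, and Zelmanov \cite{Z5}. For $p>3$ the only ones with nonzero odd part not covered by Examples 1--5 are the 4-dimensional superalgebras $D_t$ and Kac's $K_{10}$.

Simple Jordan {\em algebras} of all dimensions were classified by Zelmanov \cite{Z3}. For superalgebras, Shestakov and Zelmanov \cite[Conjecture 1.1]{SZ1} state the following problem in any characteristic $\neq 2$, and attribute it to Cantarini and Kac.

\begin{conj}\label{conj}
Every simple Jordan superalgebra with nonzero odd part is Hermitian, or a superalgebra of a superform, or $K_3$, $D_t$ or $K_{10}$, or a possibly twisted Kantor double or Cheng--Kac superalgebra.
\end{conj}

In characteristic zero, graded superalgebras of growth one are treated in \cite{KMZ}, and linearly compact ones in \cite{CK}. The paper \cite{SZ1} deals with unital superalgebras whose even part is finite dimensional or a sum of algebras of bilinear forms. Its sequel \cite{SZ2} shows that a unital counterexample of characteristic zero must lie in a certain proper variety. We solve the problem in positive characteristic.
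\\[2mm]
{\bf Theorem 1.} {\em Let $F$ be algebraically closed of characteristic $p>2$. An infinite dimensional central simple Jordan superalgebra over $F$ with nonzero odd part is isomorphic to one of the following:
\begin{itemize}
\item[I)] $R^{(+)}$, for a simple associative superalgebra $R$;
\item[II)] $H(R,*)$, for a simple associative superalgebra $R$ with a superinvolution;
\item[III)] the superalgebra of a nondegenerate superform;
\item[IV)] the Kantor double of a Jordan bracket on a unital superalgebra;
\item[V)] $JCK(Z,d)$;
\item[VI)] $V_{1/2}(Z,d)$.
\end{itemize}}

In V and VI, simplicity forces $Z$ to have no proper nonzero $d$-invariant ideal. Twisted types do not occur. Family VI is known, but is missing from Conjecture \ref{conj} except for $K_3$. Adding the results of \cite{RZ,MZ,Z5}, we obtain the following.
\\[2mm]
{\bf Corollary.} {\em Let $J$ be a simple Jordan superalgebra of characteristic $p>3$ with nonzero odd part. Over the algebraic closure of its centroid, $J$ becomes $D_t$, $K_{10}$, or a superalgebra of one of the types I--VI.}

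\smallskip
We do not revisit the finite dimensional case $p=3$, and we do not describe forms over non-closed fields. Theorem 1 follows from four statements, in each of which $J=A+M$ is central simple and $M\neq0$.
\\[2mm]
{\bf Theorem 2.} {\em The algebra $A$ is not locally nilpotent. Either $A$ acts on $M$ by scalars, or $M$ is a finitely generated $A$-bimodule.}
\\[2mm]
{\bf Theorem 3.} {\em Let $F$ be infinite. Either $J$ is of type I or II, or for every field $K\supseteq F$ all strongly prime homomorphic images of $A\otimes K$ are $PI$.}
\\[2mm]
{\bf Theorem 4.} {\em Let $F$ be algebraically closed, with $card\,F>\dim J\geq\aleph_0$. If all strongly prime images of $A$ are $PI$, then $M$ has a subbimodule of codimension one.}
\\[2mm]
{\bf Theorem 5.} {\em Let $F$ be algebraically closed of characteristic $p>2$, and let $\dim J=\infty$. If $M$ has a subbimodule of codimension one, then $J$ is of one of the types III--VI.}

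\smallskip
Several of our tools are borrowed. The filtration in Section 2 is that of Guillemin and Sternberg \cite{GS}, and its use is suggested by Posner's theorem on differentiably simple rings \cite{Pos}. Section 3 adapts Zelmanov's tetrad eaters, absorbers and interpolation argument \cite{Z1,Z3}; the last two are applied to superalgebras in \cite{SZ2}. The commuting involutions in Lemma \ref{spin} follow \cite{SZ1}.

We quote the following results. {\em Strongly prime} means prime and nondegenerate.
\begin{itemize}
\item[(F1)] A Jordan algebra that is not locally nilpotent has a nonzero strongly prime image. One without nonzero locally nilpotent ideals is nondegenerate \cite{Z2,Z4}.
\item[(F2)] Let $B$ be strongly prime. If $B$ is $PI$, then every nonzero ideal meets its center, and its central localization is simple, and is either finite dimensional or an algebra of a bilinear form. Otherwise there is a prime associative algebra $R$, with Martindale quotient ring $Q$, such that $B\subseteq Q^{(+)}$ and $B$ contains $R$ or $H(R,*)$ \cite{Z3}.
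\item[(F3)] The free special Jordan algebra has a nonzero linearization-invariant $T$-ideal $T$ closed under all $n$-tads $t_1\cdots t_n+t_n\cdots t_1$ \cite{Z3,McZ}.
\item[(F4)] (Skosyrskii) A locally nilpotent ideal of a special Jordan algebra generates a locally nilpotent ideal of any associative envelope \cite[Ch.~4]{ZSSS}.
\item[(F5)] The universal multiplication envelope of a finite dimensional Jordan algebra is finite dimensional, and a solvable ideal generates a nilpotent ideal in it \cite{Jac}. A Jordan algebra that is locally finite modulo a solvable ideal is locally finite \cite{ZhS}.
\item[(F6)] Over an algebraically closed field, an infinite dimensional simple unital Jordan superalgebra whose even part is the algebra of a nondegenerate symmetric form is a superalgebra of a superform \cite[Theorem 2]{SZ1}.
\end{itemize}

Operators act on the right. We write $\hat J=F1\oplus J$, $R(x):y\mapsto yx$,
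\begin{gather*}
\{x,y,z\}=(xy)z+x(yz)-(-1)^{|y||z|}(xz)y,\qquad xU(a)=\{a,x,a\},\\
D(x,y)=R(x)R(y)-(-1)^{|x||y|}R(y)R(x).
\end{gather*}
The $D(x,y)$ span a Lie superalgebra $\dd$ of derivations: $(xy)\delta=x(y\delta)+(-1)^{|y||\delta|}(x\delta)y$. We have
\begin{align}
D(xy,z)&=D(x,yz)+(-1)^{|x||y|}D(y,xz),\label{i1}\\
\{x,y,z\}w&=\{xw,y,z\}-\{x,yw,z\}+\{x,y,zw\},\label{i2}
\end{align}
with the usual signs in \eqref{i2} if $w$ is odd. For $x,y,z\in M$ and $a\in A$, identity \eqref{i1} and the derivation rule give
\begin{gather}
D(xa,y)-D(x,ya)=\pm D([x,y],a),\label{i3}\\
\sum_{\text{cyclic in }x,y,z}\big(z(a[x,y])-(za)[x,y]\big)=0,\label{i4}\\
[x,y]D(z,a)=x\big([y,z]a-[ya,z]\big)-y\big([x,z]a-[xa,z]\big).\label{i5}
\end{gather}

\section{Proof of Theorem 2}

Let $E$ be the unital algebra of operators on $M$ generated by $R(A)$. For a subbimodule $N\subseteq M$ put
$$\m(N)=\{a\in A\mid Ma+M(aA)\subseteq N\}.$$
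By the linearized Jordan identity this is an ideal of $A$. It is the largest ideal that annihilates $M/N$.

\begin{lem}\label{gen}
$A=[M,M]+[M,M]A$ and $M=MA$.
\end{lem}
\prf The space $[M,M]+[M,M]A=\{M,\hat A,M\}$ is an ideal of $A$ by \eqref{i2}. Its sum with $M$ is a nonzero ideal of $J$. So is $A+MA$. \ctd

\begin{lem}\label{sub}
Let $N$ be a subbimodule, let $x,y\in N$, and let $\rho(a)$ be the action of $a\in A$ on $M/N$. Then $\rho([x,y])$ commutes with $\rho(A)$, and
$$\rho([x,y]a)=\rho([x,y])\rho(a)=\rho([xa,y]).$$
\end{lem}
\prf The left side of \eqref{i3} maps $M$ into $N$, which gives the first claim. The first equality is \eqref{i4} modulo $N$. Identity \eqref{i5}, with $y$ and $z$ interchanged, gives $z([x,y]a-[xa,y])\in N$ for all $z\in M$. \ctd

\begin{lem}\label{rank}
Either $J$ is unital and $A$ acts on $M$ by scalars, or every finite subset of $A$ lies in $\m(N)$ for some finitely generated $N$.
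\end{lem}
\prf The operators in $E$ whose image lies in a finitely generated subbimodule form an ideal $E_0$. Let $\rho(a)$ be the class of $R(a)$ in $E/E_0$. Taking $N=xE+yE$, we see that Lemma \ref{sub} holds for this $\rho$ and all $x,y\in M$. By Lemma \ref{gen}, $E/E_0$ is commutative. Since $R(bD(a,c))$ is a commutator, $\rho$ vanishes on associators of $A$.

Put $\rho(M)=0$. By what we have just seen, the form $\rho(uv)$ on $J$ is associative. Its radical is an ideal, and it contains $ME_0$, because $\rho([xn,y])=\rho([x,y])(n+E_0)$ for $n\in E$.

Suppose that $\rho\neq0$. Then the radical is zero, so $E_0=0$. For $c\in[M,M]$ and $u,v,w\in J$,
$$\rho(((cu)v)w)=\rho(c)\rho((uv)w)=\rho((c(uv))w).$$
So $R(c)$ lies in the centroid. Hence $J$ is unital and $[M,M]=F1$. If $[x,y]=1$, then $\rho(a)=\rho([xa,y])$ is a scalar for every $a\in A$.

Suppose that $\rho=0$. For $x,y\in M$ choose a finitely generated $N$ containing $x$, $y$ and $M[x,y]$. Then $[x,y]\in\m(N)$ by Lemma \ref{sub}. The union of the ideals $\m(N)$ over all finitely generated $N$ is directed, so it equals $A$ by Lemma \ref{gen}. \ctd

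\smallskip
Consider the Tits--Kantor--Koecher Lie superalgebra $L=(sl_2\otimes\hat J)\oplus\dd$. Here
$$[g\otimes x,h\otimes y]=[g,h]\otimes xy+(g|h)D(x,y),\qquad [g\otimes x,\delta]=g\otimes x\delta,$$
where $(g|h)$ is a suitable multiple of the trace form. Let $N$ be a subbimodule, and let $\dd'\subseteq\dd$ be the stabilizer of $A+N$. Put $L_{(-1)}=L$ and, for $k\geq 0$,
$$L_{(0)}=sl_2\otimes(\hat A+N)+\dd',\qquad L_{(k+1)}=\{l\in L_{(k)}\mid [l,L]\subseteq L_{(k)}\}.$$
Let $J_{(k)}=\{u\in J\mid sl_2\otimes u\subseteq L_{(k)}\}$.

\begin{lem}\label{filt}
\begin{itemize}
\item[(a)] $J_{(k)}J_{(l)}\subseteq J_{(k+l)}$ for $k,l\geq-1$ with $k+l\geq -1$. If $N\neq M$, then $\bigcap_kJ_{(k)}=0$.
\item[(b)] $\m(N)\subseteq J_{(1)}$.
\item[(c)] If $N\ne M$ and $L/L_{(0)}$ is odd and finite dimensional, then $\dim J<\infty$.
\end{itemize}
\end{lem}
\prf (a) As $L_{(0)}$ is a subalgebra, the Jacobi identity and induction give $[L_{(k)},L_{(l)}]\subseteq L_{(k+l)}$. The first claim follows by taking $g,h$ with $(g|h)=0$. In particular $J_{(k)}J\subseteq J_{(k-1)}$, so the intersection is an ideal contained in $A+N$.

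(b) Let $a\in\m(N)$, $b\in A$ and $x\in M$. The elements $ax$, $aD(b,x)$ and $bD(a,x)$ lie in $N$. Hence $[sl_2\otimes a,L]\subseteq L_{(0)}$.

(c) Put $Y=L/L_{(0)}$. Taking $k+1$ successive brackets embeds $L_{(k)}/L_{(k+1)}$ in the space of skew-symmetric $(k+1)$-linear maps from $Y$ to $Y$. So all these quotients are finite dimensional, and they vanish for $k\geq\dim Y$. Now use (a). \ctd

\medskip
{\bf\underline{Proof of Theorem 2.}}\\[2mm]
Assume the second alternative of Lemma \ref{rank}. We have $M=(MA)A$, and $(M\m(N))\m(N)\subseteq J_{(1)}$ by Lemma \ref{filt}. Therefore every finite subset of $J$ lies in $J_{(1)}$ for a suitable finitely generated $N$.

Take $x\neq0$ in $J$. The ideal generated by $xJ$ contains $x$. So $x=xw$, where $w$ is a polynomial without constant term in some $R(y_1),\ldots,R(y_m)$. Choose a finitely generated $N$ for which $x,y_1,\ldots,y_m\in J_{(1)}$. Then $x=xw^k\in J_{(k+1)}$ for every $k$. By Lemma \ref{filt}(a), $N=M$.

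Let $x_1,\ldots,x_n$ generate $M$. Since $M=MA$, we have $x_i=\sum_jx_jn_{ij}$, where the $n_{ij}$ are polynomials without constant term in operators from $R(A)$. If $A$ were locally nilpotent, the $n_{ij}$ would generate a nilpotent algebra by (F5), and $M$ would be zero. \ctd

\section{Proof of Theorem 3}

Let $\mathcal A$ be the free associative superalgebra on a large set of even and odd generators, with the superinvolution $*$ that fixes them. Let $\mathcal S\subseteq\mathcal A^{(+)}$ be the Jordan subsuperalgebra that they generate. Let $\Sigma$ be the kernel of the map from the free Jordan superalgebra onto $\mathcal S$. We write $\Sigma(J)$ for the ideal spanned by the values of $\Sigma$ on $J$, and $\Sigma^n$ for the $n$-fold iterate of this operation.

\begin{lem}\label{herm}
If $\Sigma(J)=0$, then $J$ is of type I or II, or $A$ satisfies a multilinear identity that fails in some special Jordan algebra.
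\end{lem}
\prf Any parity-preserving map from the generators to $J$ extends to $\mathcal S$. Fix an epimorphism $\pi:\mathcal S\to J$. Let $\mathcal T\subseteq\mathcal S$ be spanned by the values on $\mathcal S$ of the superizations of the multilinear elements of the ideal $T$ from (F3). It is an ideal of $\mathcal S$. If $\pi(\mathcal T)=0$, the second alternative holds. So let $\pi(\mathcal T)=J$.

Let $\mathcal B$ be the associative subalgebra generated by $\mathcal T$. By (F3), $H(\mathcal B,*)=\mathcal T$. Put $Q=\mathcal T\cap\ker\pi$. Let $\mathcal I$ and $\mathcal I_0$ be the ideals of $\mathcal B$ generated by $Q$ and by $\mathcal T\circ Q$, respectively.

The space $\mathcal I_0\cap\mathcal T$ is spanned by the elements $h(q)=u(t\circ q)w+(u(t\circ q)w)^*$, where $q\in Q$, $t\in\mathcal T$, and $u,w$ are words in $\mathcal T$. For a new generator $z$, the element $h(z)\in\mathcal T$ is a Jordan polynomial that is linear in $z$. Hence $\pi(h(q))=0$, and $\mathcal I_0\cap\mathcal T\subseteq Q$.

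Modulo $\mathcal I_0$, the elements of $Q$ anticommute with $\mathcal T$, in the super sense. So they both commute and anticommute with $\mathcal T\circ\mathcal T$, and therefore annihilate it. Hence $h\circ(\mathcal T\circ\mathcal T)\subseteq\mathcal I_0\cap\mathcal T$ for every $h\in\mathcal I\cap\mathcal T$. This gives $\pi(h)J=0$, so $h\in Q$. Thus $J\cong H(\mathcal B/\mathcal I,*)$.

Factor $\mathcal B/\mathcal I$ by a $*$-ideal that is maximal among those meeting $J$ trivially. The quotient is generated by $J$, so it is $*$-simple. It is either simple or the sum of two simple ideals exchanged by $*$. These are the cases II and I. \ctd

\smallskip
A subspace $K$ of a Jordan superalgebra $\mathcal J$ is an {\em inner ideal} if $\{K,\hat{\mathcal J},K\}\subseteq K$. Its {\em absorber} $Ab(K)=\{z\in K\mid z\mathcal J\subseteq K\}$ is again inner, by \eqref{i2}. It is the kernel of the homomorphism $K\to End(\mathcal J/K)^{(+)}$, $z\mapsto2R(z)$. Hence
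\begin{equation}\label{abs}
\Sigma^n(K)\subseteq Ab^n(K),\qquad Ab^n(K)\mathcal J\subseteq Ab^{n-1}(K).
\end{equation}

\begin{lem}\label{pi}
If $\Sigma(J)=J$, then every strongly prime image $B$ of $A$ is $PI$.
\end{lem}
\prf Suppose not. Take $R$ and $Q$ as in (F2), and let $\f:A\to B\subseteq Q$ be the projection. We use Amitsur's theorem: $R$ is $PI$ if $H=H(R,*)$ satisfies an associative polynomial identity \cite{Ami}. If $R$ is $PI$, then so are $Q$ and $B$.

Let $B_n$ be the span of the associative products of at most $n$ elements of $B$. We claim that $B_4$ contains a nonzero ideal $I$ of $R$. This is clear if $R\subseteq B$. Otherwise $H\subseteq B$ and $[H,H]\neq0$. Define $H_n$ in the same way as $B_n$. We have $[H,R]\subseteq H_2$, and so $[h,h']r=[h,h'r]-h'[h,r]\in H_3$ for $h,h'\in H$. For $y\in[H,H]\hat R$ we get $ry=yr+[r,y]\in H_4$. The claim follows.

Fix $b\in A$ with $\f(b)\neq0$. It is a sum of values of multihomogeneous polynomials from $\Sigma^4$, say of degrees at most $d$. Fix distinct nonzero $c_0,\ldots,c_{2d}\in F$. For any $a\in A$ put
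$$f_i=\prod_{k\neq i}\frac{c_kt-a}{c_k-c_i}\in\hat A[t],\qquad K_k=J[t]\,U(c_kt-a).$$
The $K_k$ are inner ideals of $J[t]$. Since $\sum f_i=t^{2d}$, we have $t^{4d}x=\sum_{i,j}\{f_i,x,f_j\}$ for $x\in J$. Also $\{f_i,x,f_j\}\in K_k$ whenever $k\neq i,j$.

Substitute these sums in the expression for $b$, and expand into partial linearizations. Each of them still belongs to $\Sigma^4$ and involves at most $2d$ indices, so all its arguments lie in a single $K_k$. With $n=4d^2$, we obtain from \eqref{abs}
$$t^nb=\sum_kz_k,\qquad z_k\in Ab^4(K_k)\cap A[t],\qquad\deg_tz_k\leq n.$$

Choose $k$ such that $\f(z_k)=\sum q_it^i\neq0$. Using $zy=2z\circ y-yz$, \eqref{abs} and induction, we see that $\f(z_k)B_4$ lies in the left ideal $Q[t](c_kt-\f(a))$. Evaluation on the right at $t=\f(a)/c_k$ gives
$$\sum_{i=0}^nc_k^{-i}q_i\,r\,\f(a)^i=0\qquad\text{for all }r\in I.$$
By Martindale's lemma \cite{BMM}, the elements $1,\f(a),\ldots,\f(a)^n$ are linearly dependent over the extended centroid of $R$. The number $n$ does not depend on $a$. So $B$ satisfies the associative identity $\sum_\sigma sgn(\sigma)\,x^{\sigma(0)}y_1x^{\sigma(1)}\cdots y_nx^{\sigma(n)}=0$. Hence $R$ is $PI$, a contradiction. \ctd

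\medskip
{\bf\underline{Proof of Theorem 3.}}\\[2mm]
If $\Sigma(J)=0$, use Lemma \ref{herm}; a multilinear identity of $A$ also holds in $A\otimes K$. Otherwise $\Sigma(J\otimes K)=J\otimes K$, and Lemma \ref{pi} applies to $J\otimes K$. \ctd

\section{Proof of Theorem 4}

By Theorem 2 we may assume that $M$ is finitely generated. Since $F$ is large, an operator that commutes with an irreducible action on a space of dimension $<card\,F$ is a scalar. Call a Jordan algebra {\em classical} if it is central simple and unital, and is either finite dimensional or an algebra of a bilinear form.

\begin{lem}\label{point}
There is an epimorphism $\chi:A\to S_0$ onto a classical algebra. Let $\q$ be the kernel of its unital extension to $\hat A$. Then $\{\q^3,M,\q^3\}$ is a proper subbimodule of $M$.
\end{lem}
\prf By Theorem 2, (F1) and (F2), $A$ has a strongly prime image $B$ with a central element $z\neq0$. We claim that $(1-cz)B\neq B$ for some $c\in F$. Otherwise all the operators $1-cz$ are invertible on $B$, because $B$ is prime. Then $z$ is transcendental, and the elements $(1-cz)^{-1}z$ are linearly independent. This contradicts $card\,F>\dim B$.

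The algebra $B/(1-cz)B$ is unital. Any simple image $S_0$ of it is classical by (F1) and (F2).

The space $\q^3$ is an ideal of $\hat A$, so $\{\q^3,M,\q^3\}$ is a subbimodule by \eqref{i2}. Let $a\in\q^3$ and $x,y\in M$. Then $aD(x,y)\in\q$, which means that $\chi([xa,y])=\chi([x,ya])$. Hence $\chi(\{x,a,y\})=2\chi([xa,y])$. Applying $\chi$ to
$$\{x,a,y\}a=\{xa,a,y\}-\{x,a^2,y\}+\{x,a,ya\},$$
we get $\chi([xU(a),y])=0$. But $\chi([M,M])\neq0$ by Lemma \ref{gen}. \ctd

\smallskip
Fix a maximal subbimodule $N\supseteq\{\q^3,M,\q^3\}$. Put
$$W=M/N,\qquad\m=\m(N),\qquad\f:A\to S=A/\m.$$
Then $W$ is an irreducible $S$-bimodule, and no nonzero ideal of $S$ annihilates it. We have $S\neq0$ because $M=MA$. Write $R_s$ for the action of $s\in S$ on $W$. The ideal $I=\f(\q^3\cap A)$ satisfies $\{I,W,I\}=0$.

\begin{lem}\label{split}
If $I$ is not solvable, then it is classical, and it is a direct summand of $S$.
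\end{lem}
\prf Let $Y$ be a nonsolvable ideal of $S$. The nonzero space of operators $R(Y^3)+D(Y^3,S)$ is normalized by $R(S)$. So its image in $W$ is $W$, and its common kernel is zero. By \eqref{i1} it lies in the algebra generated by $R(Y)$. Hence
\begin{equation}\label{ann}
WY=W,\qquad\text{and}\qquad wY=0\ \text{ implies }\ w=0.
\end{equation}
This applies both to $I$ and to $I^3\subseteq I^2$.

The linearized Jordan identity can be written as
$$\{z,n,s\}m-\{zn,s,m\}=\{ns,z,m\}-\{n,zs,m\}.$$
For $z\in W$, $s\in S$ and $n,m\in I$ the right side is zero. Therefore, by \eqref{ann}, the rule $(zn)\ell(s)=\{z,n,s\}$ correctly defines an operator $\ell(s)$ on $W$, and $(w\ell(s))m=\{w,s,m\}$. In operator form,
$$R_n\ell(s)=R_{ns}+[R_n,R_s],\qquad \ell(s)R_n=R_{ns}+[R_s,R_n]\qquad(n\in I).$$
It follows that $\ell(n)=2R_n$, that $\ell(s)\circ\ell(n)=\ell(sn)$, and that $r(s)=2R_s-\ell(s)$ commutes with $\ell(I)$. In particular, $\ell$ embeds $I$ in $End(W)^{(+)}$.

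Let an operator $c$ commute with $\ell(I)$. Then $[c,\ell(s)]$ anticommutes with $\ell(I)$. So it both commutes and anticommutes with $\ell(I^2)$, and it is zero by \eqref{ann}. We conclude that $r(S)$ commutes with $\ell(S)$, and that
\begin{equation}\label{schur}
\text{an operator commuting with }\ell(I)\text{ and }r(S)\text{ is a scalar.}
\end{equation}

The identity $D(s^2,n)=2D(s,sn)$ gives $[\ell(s^2),\ell(n)]=[\ell(s)^2,\ell(n)]$. So $\ell(s^2)-\ell(s)^2$ is a scalar, and $F+\ell(S)$ is a special Jordan algebra. Its associative envelope has no nonzero locally nilpotent ideal. Indeed, such an ideal would generate a locally nilpotent ideal in the irreducible algebra generated by $\ell(S)$ and $r(S)$. By (F4), no nonzero ideal of $S$ contained in $I$ is locally nilpotent.

Any two nonzero ideals $Y_1,Y_2\subseteq I$ of $S$ intersect. Otherwise $\ell(Y_1)$ and $\ell(Y_2)$ anticommute, so $\ell(Y_1^2)\ell(Y_2)=0$, against \eqref{ann}. Now let $Y$ be maximal among the ideals of $S$ with $Y\cap I=0$. By the above and (F1), $S/Y$ is strongly prime. It is $PI$ by hypothesis.

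By (F2), $I$ contains a nonzero central element $z$ of $S/Y$. For $a\in I$, the operator $[\ell(z),\ell(a)]$ commutes with $\ell(I)$, so it is a scalar $\alpha$ by \eqref{schur}. Likewise $[\ell(z^2),\ell(a)]=2\alpha\ell(z)$ is a scalar. This forces $\alpha=0$, and then $\ell(z)$ is a scalar by \eqref{schur}. Thus $I$ has a unit, so it is a direct summand of $S$, and $I\cong S/Y$ has center $F$. It is classical by (F2). \ctd

\begin{lem}\label{ss}
$S$ is a direct sum of one or two classical algebras.
\end{lem}
\prf By Lemma \ref{split}, $S$ has a solvable ideal $Y$ such that $S/Y$ is a sum of at most two classical algebras. By (F5), $S$ is locally finite. If $WY\neq0$, then any $w\neq0$ satisfies $w=wn$ for some $n$ in the ideal of operators generated by $R(Y)$. The operator $n$ involves only a finite dimensional subalgebra of $S$, so it is nilpotent by (F5). Hence $WY=0$ and $Y=0$. \ctd

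\smallskip
For the rest of the section we assume that $\dim W>1$ and look for a contradiction. The unit of each summand of $S$ acts on $W$ as $1$ or $\frac12$, since its Peirce spaces are subbimodules.

\begin{lem}\label{inv}
$[N,N]\subseteq\m$ and $\m D(M,M)\subseteq\m$.
\end{lem}
\prf Let $x,y\in N$. By Lemma \ref{sub}, $[x,y]$ and all $[xa,y]$ act on $W$ as scalars. If the first scalar were nonzero, every $a\in A$ would act as a scalar. So it is zero, and $[x,y]\in\m$ by the same lemma. It follows that $D(N,M)$ preserves $N$, and hence preserves $\m$.

For $a\in\m$ we therefore have a symmetric map
$$\delta_a:W\times W\to S,\qquad\delta_a(x,y)=\f(aD(x,y)).$$
By \eqref{i3}, $\delta_a(xs,y)=\delta_a(x,ys)$. For $x,w\in M$ put $\beta(w,x)=\f([wa,x])$, so that $\beta(w,x)+\beta(x,w)=\delta_a(x,w)$. Apply $D(x,x)$ to $wa$ and reduce modulo $N$. This gives $w\delta_a(x,x)=2x\beta(w,x)$ in $W$. Consequently
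\begin{equation}\label{rk}
\delta_a(w\delta_a(x,x),w)+\delta_a(x\delta_a(w,w),x)=2\delta_a(x\delta_a(x,w),w).
\end{equation}

Suppose that some $\delta_a$ has a nonzero component in the summand $S_1$, with unit $e$. For fixed $x,y$, the map $a\mapsto\delta_a(x,y)e$ is a bimodule homomorphism $q(x,y):\m\to S_1$. Choose a linear functional $f$ on the space of such homomorphisms for which the form $g=f(q(\cdot,\cdot))$ is nonzero.

The bimodule $S_1$ is irreducible, with centralizer $F$. So linearly independent homomorphisms $t_1,\ldots,t_k$ map $\m$ onto $S_1^k$. Hence, given $x$ and $w$, there is $a\in\m$ such that $\delta_a=ge$ on the three pairs $(x,x)$, $(x,w)$, $(w,w)$. Then \eqref{rk} reads $g(x,x)g(w,w)=g(x,w)^2$. Thus $g$ has rank one. Its radical is a subbimodule of codimension one in $W$, a contradiction. \ctd

\begin{lem}\label{fin}
$\dim S=\infty$.
\end{lem}
\prf Suppose not. Let $N_1\subseteq N$ be the subbimodule generated by $M\m$. The finitely generated $S$-bimodule $M/N_1$ is finite dimensional. By Lemma \ref{inv}, the stabilizer of $A+N_1$ contains $\dd_{\bar0}$. It also contains $D(A,N_1)+D(\m,M)$, which has finite codimension in $\dd_{\bar1}=D(A,M)$. Lemma \ref{filt}(c), applied to $N_1$, gives $\dim J<\infty$. \ctd

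\smallskip
So $S=J(V)\oplus S_2$, where $\dim V=\infty$ and $S_2$ is classical or zero. Let $e$ be the unit of $J(V)$.

\begin{lem}\label{spin}
The algebra $S$ acts unitally on $W$, and there is $z\in M$ with the following properties: $\f([M,z])=F1$, $\f([N,z])=0$, and $[M,M]D(z,A)\subseteq N$.
\end{lem}
\prf {\bf\underline{Case 1.}} $R_e=\frac12$.

The operators $\gamma_u=2R_u$, $u\in V$, satisfy the Clifford relations and commute with $R(S_2)$. Write $\f([x,y])=c_1+c_2$, where $c_1=\omega e+\pi$, $\pi\in V$ and $c_2\in S_2$. Put $\Omega(x,y)=R_{c_1}-R_{c_2}$. Identity \eqref{i4} with $\f(a)=e$ gives $W\Omega(x,y)\subseteq xS+yS$.

Take mutually orthogonal nondegenerate 4-dimensional subspaces $V_1,\ldots,V_6$ of $V$. Let $t_j$ be the product of the $\gamma_u$ over an orthonormal basis of $V_j$. The $t_j$ are commuting involutions, so they split $W$ into weight spaces indexed by $\{\pm1\}^6$. An operator from $R(S)$ changes at most one sign. If the images of $x$ and $y$ in $W$ lie in weight spaces, then $W\Omega(x,y)$ lies in the sum of at most 14 weight spaces.

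On the other hand, each $V_j$ contains a unit vector $u_j\perp\pi$. The even products of the $\gamma_{u_j}$ are invertible and commute with $\Omega(x,y)$, and they move any weight to 32 different weights. Hence $\Omega(x,y)=0$. By linearity this holds for all $x,y\in M$.

Now $R_{c_1}=R_{c_2}$ commutes with all $\gamma_u$, so $\pi=0$. If $S_2=0$, then also $\omega=0$, against Lemma \ref{gen}. So $S_2\neq0$, its unit acts as $\frac12$, and $\f([M,M])=F1$. Take $z$ with $\f([M,z])\neq0$, choosing it in $N$ if possible. It has the required properties.

\smallskip
{\bf\underline{Case 2.}} $R_e=1$.

Here $S=J(V)$. If $\f([M,N])=0$, then $\m+N$ is a proper ideal of $J$, and so is zero. By (F6), $J$ is a superalgebra of a superform, and $\dim W=1$. So we can choose $z\in N$ with $\f([M,z])\neq0$. By Lemma \ref{inv}, $\f([x,z])=\omega(x)+\pi(x)$ for linear maps $\omega:W\to F$ and $\pi:W\to V$. It remains to prove that $\pi=0$.

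For $u,u',b\in V$ we have
\begin{equation}\label{meson}
R_uR_bR_{u'}+R_{u'}R_bR_u=(u,b)R_{u'}+(u',b)R_u.
\end{equation}
We claim that any two vectors $b,b'\in V$ annihilate a common nonzero element of $W$. Choose orthonormal $v_1,\ldots,v_9$ such that $b,b'$ lie in the span of the first four. The $p_i=R_{v_i}^2$ are commuting idempotents, with $R_{v_i}=p_iR_{v_i}$, and $R_{v_i}p_j=(1-p_j)R_{v_i}$ for $i\neq j$. Let $w$ be a common eigenvector. If $wp_i=w$ for some $i$, then each of the other eight $p_j$ annihilates $w$ or $wv_i$. So in any case some nonzero element is annihilated by four of the $v_j$. The automorphisms $U(v)$, $v^2=1$, of the split extension $S+W$ realize all permutations of the $v_j$ up to sign. The claim follows.

Put $T(u,b)=(u,b)-R_bR_u$. By \eqref{i4},
\begin{equation}\label{sym}
wT(\pi(x),b)=xT(\pi(w),b)\qquad(w,x\in W).
\end{equation}
By \eqref{meson}, the operator $\Phi(u,u')=T(u,b)T(u',b')-(u',b)T(u,b')$ is skew-symmetric in $u,u'$. So $w\Phi(\pi(x),\pi(y))$ is symmetric in $w,x$ and skew-symmetric in $x,y$. It is therefore zero. Taking $w\neq0$ with $wb=wb'=0$, we get
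$$(\pi(x),b)(\pi(y),b')=(\pi(y),b)(\pi(x),b').$$
Thus $\pi(x)=f(x)u$ for a linear functional $f$ and a vector $u$.

Suppose that $\pi\neq0$, and choose $b$ with $(u,b)\neq0$. By \eqref{sym}, $T(u,b)$ annihilates $\ker f$. On $\ker R_b$ it acts as the scalar $(u,b)$. So $\dim\ker R_b\leq1$. By the claim, $\ker R_b$ is a line annihilated by all of $V$. This line is a subbimodule, a contradiction. \ctd

\medskip
{\bf\underline{Proof of Theorem 4.}}\\[2mm]
Take $z$ from Lemma \ref{spin}, and define $\omega:W\to F$ by $\f([x,z])=\omega(x)1$. Let $\omega(x)=0$ and $\omega(y)=1$. Identity \eqref{i5} gives, in $W$,
$$xa-\omega(ya)x+\omega(xa)y=0\qquad(a\in A).$$
Applying $\omega$, we get $2\omega(xa)=0$. So $\ker\omega$ is a subbimodule of codimension one in $W$. This contradicts $\dim W>1$. \ctd

\section{Proof of Theorem 5}

Put $J^\sharp=J$ if $J$ is unital, and $J^\sharp=\hat J$ otherwise. Let $A^\sharp$ be its even part. Every nonzero ideal of $J^\sharp$ contains $J$.

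By hypothesis there are linear functionals $\lambda\neq0$ on $M$ and $\tau$ on $A^\sharp$ such that $\lambda(xa)=\lambda(x)\tau(a)$. Extend both by zero to $J^\sharp$. Put $\la x,y\ra=\tau(xy)-\tau(x)\tau(y)$, and choose $v\in M$ with $\lambda(v)=1$. For all $x,y,z\in J^\sharp$,
\begin{align}
\lambda(xy)&=\lambda(x)\tau(y)+\tau(x)\lambda(y),\label{l1}\\
\lambda(zD(x,y))&=\la z,x\ra\lambda(y)-(-1)^{|x||y|}\la z,y\ra\lambda(x).\label{l2}
\end{align}
The second formula follows from the first. It shows that
\begin{equation}\label{l3}
\lambda(zD(v,v))=\lambda(zD(x,v))=0\quad\text{implies}\quad\la z,x\ra=0.
\end{equation}

The space $B=\ker\lambda$ is a subalgebra of $J^\sharp$. Call a subspace {\em invariant} if it is preserved by $\dd$. Let $P$ be the largest invariant subspace of $B$. It is a subalgebra containing $1$.

\begin{lem}\label{P}
An invariant subspace annihilated by $\lambda$ and $\tau$ is zero. The superalgebra $P$ is associative, $J^\sharp$ is an associative $P$-module, and $a^p=\tau(a)^p$ for even $a\in P$.
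\end{lem}
\prf By \eqref{l1} and \eqref{l3}, for $a\in P$ we have $\lambda(ax)=\tau(a)\lambda(x)$ and $\tau(ax)=\tau(a)\tau(x)$. So the largest invariant subspace annihilated by $\lambda$ and $\tau$ is an ideal. It does not contain $v$, so it is zero.

The elements $(ab)x-a(bx)$, with $a,b\in P$, span such a subspace. For even $a\in P$, so does $a^p-\tau(a)^p$, because $a^p\dd=0$. \ctd

\smallskip
Let $V$ be the quotient of $B'=B\cap\ker\tau$ by the radical of the form $\la\,,\ra$ on $B'$. Define $\psi:B\to J(V)$ by $\psi(\alpha1+x)=\alpha1+\bar x$ for $x\in B'$.

\begin{lem}\label{psi}
The map $\psi$ is an epimorphism, and $A^\sharp\cap\ker\psi$ is nil. In particular, $A$ is algebraic.
\end{lem}
\prf For $x,y\in B'$ we have $\lambda((xy)\dd)=0$ by \eqref{l1}. So $\la xy,J\ra=0$ by \eqref{l3}, and $\psi$ is a homomorphism.

Let $a\in A^\sharp\cap\ker\psi$, and let $\delta_1,\ldots,\delta_k\in\dd$ be homogeneous. Choose Grassmann monomials $\epsilon_i$ of positive degree, in disjoint sets of generators, with $|\epsilon_i|=|\delta_i|$. Then $\prod(1+\delta_i\otimes\epsilon_i)$ is an automorphism of $G(J^\sharp)$. Let $y$ be the image of $a$.

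Extend $\lambda$ and $\tau$ to $G$-valued maps. Then \eqref{l1} and \eqref{l2} hold in $G(J^\sharp)$, without the sign. The elements $\alpha=\tau(y)$ and $\beta=\la y,y\ra$ of $G_{\bar0}$ have no constant term, so $\alpha^p=\beta^p=0$. Put $l_n=\lambda(y^n)$ and $t_n=\tau(y^n)\lambda(y)$. From \eqref{l1}, \eqref{l2} and $yD(y^n,y)=0$ we get
$$l_{n+1}=\alpha l_n+t_n,\qquad t_{n+1}=\alpha t_n+\beta l_n.$$
Hence $l_n=0$ for $n>4p$. The coefficient of $\epsilon_1\cdots\epsilon_k$ gives $\lambda(a^n\delta_1\cdots\delta_k)=0$. So $a^n\in P$ and $\tau(a^n)=0$, and $a^{np}=0$ by Lemma \ref{P}. \ctd

\begin{lem}\label{kan}
If $P\neq F1$, then $J$ is a Kantor double of $P$.
\end{lem}
\prf The space $J D(P,J)$ is invariant. It lies in $P$, by \eqref{l2} and \eqref{l3}. Suppose that $\tau$ annihilates it. Then $D(P,J)=0$ by Lemma \ref{P}, so $(ax)y=a(xy)$ for $a\in P$. Hence $P\dd=0$, and $a-\tau(a)=0$ for all $a\in P$ by the same lemma. This is a contradiction.

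So there are homogeneous $\delta\in D(P,J)$ and $y\in J$ such that $c=y\delta$ has $\tau(c)\neq0$. By Lemma \ref{P}, $c$ is invertible in $P$, and $P\delta=0$. In particular $J=J^\sharp$.

For every $x\in J$ we have $xc\pm(x\delta)y=(xy)\delta\in P$. Hence $J=P+Py$. Since $\lambda\neq0$, the element $y$ is odd, and so is $\delta$. From $(ay)\delta=ac$ we see that $J=P\oplus Py$, that $Py$ is a free $P$-module, and that $\ker\delta=P$. Finally, for $a,b\in P$,
$$((ay)(by))\delta=(ay)(bc)-(-1)^{|b|}(ac)(by)=0.$$
So $(Py)(Py)\subseteq P$, and this product defines the bracket. \ctd

\smallskip
From now on $P=F1$.

\begin{lem}\label{v0}
If $V_{\bar0}=0$, then $J$ is a superalgebra of a superform.
\end{lem}
\prf The space $A^\sharp+AD(A,M)$ is invariant. It lies in $B$ by \eqref{l2}. So $A^\sharp=F1$, and $J=F1+M$. \ctd

\smallskip
Now let $V_{\bar0}\neq0$. By Lemma \ref{psi}, a unit vector $\bar s\in V_{\bar0}$ lifts to an element $s\in A^\sharp$ with $s^2=1$. Let
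$$J^\sharp=C_1+X+C_2$$
be the Peirce decomposition for $e_1=\frac12(1+s)$ and $e_2=\frac12(1-s)$. The operator $R(s)$ acts on the three summands as $1,0,-1$. A subscript $i$ will denote the component in $C_i$.

Since $\tau(s)=0$, we have $\lambda(Js)=0$. So $C_i\subseteq B$, and we may take $v\in X$. Also $\tau(X)=0$, $\psi(C_i)=F\psi(e_i)$, and $\psi(X\cap B)=V'$, the orthogonal complement of $\bar s$. Put
$$\kk_i=C_i\cap\ker\psi=C_i\cap\ker\tau,\qquad\dd^+=\{\delta\in\dd\mid s\delta=0\}.$$
Then $D(X,X)\subseteq\dd^+$. For $\delta\in\dd$ we have $s\delta\in X$, and $sD(s,x)=x$ for $x\in X$. Hence $\dd=\dd^++D(s,X)$.

For $a\in C_1$ and $x,y\in X$ we have $aD(x,y)\in C_1$ and $\{x,a,y\}\in C_2$. That is,
\begin{equation}\label{peirce}
((xa)y)_2=(x(ay))_2,\qquad((xa)y+x(ay))_1=\pm(xy)a.
\end{equation}
The same holds with the indices exchanged.

\begin{lem}\label{plus}
\begin{itemize}
\item[(a)] $X\cap B$ contains no nonzero $\dd^+$-invariant subspace.
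\item[(b)] If $c_1\in C_1$ and $c_2\in C_2$ act equally on $X$, then $c_1+c_2\in F1$.
\item[(c)] The operators $R(C_1+C_2)$ supercommute on $X$, and $a\mapsto2R(a)$ maps each $C_i$ isomorphically onto an associative commutative superalgebra of operators on $X$.
\end{itemize}
\end{lem}
\prf Let $X_0$ be the largest $\dd^+$-invariant subspace of $X\cap B$. By \eqref{l3}, $\la X_0,X\ra=0$. So the $\dd^+$-invariant space $X(X_0X)$ lies in $B$, and hence in $X_0$. Put $C=\{c\in C_1+C_2\mid X(cs)\subseteq X_0\}$. For $x\in X$, $c\in C$ and $y\in X_0$,
$$cD(s,x)=(cs)x\in X_0,\qquad yD(s,x)=-(yx)s\in C.$$
Thus $C+X_0$ is an invariant subspace of $B$, so it equals $F1$. This proves (a) and (b).

By \eqref{l2}, the $\dd^+$-invariant space $XD(C_1+C_2,C_1+C_2)$ lies in $B$, so it is zero. The Peirce action of $C_i$ on $X$ is a Jordan homomorphism $a\mapsto 2R(a)$, and it is injective by (b). This proves (c). \ctd

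\begin{lem}\label{iso}
If $Y_i=\psi(v\kk_i)$ is nonzero, then $V'$ is even and 2-dimensional, and $Y_i$ is an isotropic line in it.
\end{lem}
\prf Let $i=1$, and let $a,b\in\kk_1$ have the same parity. By \eqref{peirce} and Lemma \ref{plus}(c), $((va)(bv))_2=(v(cv))_2$, where $c=\frac12ab$ is even. Again by \eqref{peirce}, $(v(cv))_2=((vc)v)_2=-(v(cv))_2$, so this element is zero. But $\psi((va)(bv))=\la va,bv\ra1$. Hence $Y_1\subseteq V'$ is totally isotropic.

Let $\delta=D(w,w')$ with $w,w'\in X\cap B$. It preserves $\kk_1$, and $v\delta\in B$ by \eqref{l2}. From $(va)\delta=v(a\delta)\pm(v\delta)a$ we see that $Y_1$ is invariant under $D(V',V')$.

Take homogeneous $y\in Y_1$ and $w\in V'$ with $(y,w)=1$. If $w'\in V'$ is orthogonal to $y$, then $w'=yD(w,w')\in Y_1$. So the totally isotropic space $Y_1$ is the hyperplane $y^\perp$ of $V'$, and $\dim V'=2$. If $y$ were odd, then $2w=yD(w,w)$ would lie in $Y_1$, which is false. \ctd

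\begin{lem}\label{triv}
Let $Y_1=Y_2=0$. Then $D(X\cap B,X)$ maps $C_i$ into $\kk_i$. Either $J$ is a superalgebra of a superform, or $V'=0$ and $\tau(\kk_iD(v,v))\neq0$ for some $i$.
\end{lem}
\prf Since $X=Fv+X\cap B$, we have $X\kk_i\subseteq\ker\psi$. Let $a\in\kk_i$ and $x,y\in X$. If $y\in B$, then $(xa)y\in\kk_1+\kk_2$. By \eqref{peirce}, the same is true if $x\in B$. This proves the first claim.

Suppose that $V'\neq0$. Take $w,w'\in X\cap B$ with $\la w,w'\ra=1$, and put $\delta=D(w',v)$. By \eqref{l2}, $w\delta\in v+X\cap B$. Therefore
$$[D(w,v),\delta]\in\pm D(v,v)+D(X\cap B,X),$$
and $D(v,v)$ preserves both $\kk_i$.

Now suppose that $D(v,v)$ preserves both $\kk_i$. Then also $(va)v\in\kk_1+\kk_2$ for $a\in\kk_i$. Indeed, this element is odd if $a$ is odd, and it equals $\frac12aD(v,v)$ if $a$ is even. By Lemma \ref{plus}(c), $\kk_1+\kk_2+X\kk_1+X\kk_2$ is an ideal of $J^\sharp$. It lies in $B$, so it is zero.

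Hence $C_i=Fe_i$ and $\dim X=\infty$. Write $xy=q_1(x,y)e_1+q_2(x,y)e_2$ for $x,y\in X$. Identity \eqref{i1}, applied to $e_1$, shows that $(q_1-q_2)(x,y)z\in Fx+Fy$ for every $z\in X$. So $q_1=q_2$. As $X$ is not an ideal with zero product, $1\in X^2\subseteq J$. Thus $J=F1+(Fs+X)$ is a superalgebra of a superform. \ctd

\begin{lem}\label{kap}
If $V'=0$ and $\tau(\kk_1D(v,v))\neq0$, then $J\cong V_{1/2}(C_1,d)$, where $d=D(v,v)$.
\end{lem}
\prf The space $X_{\bar0}+X_{\bar0}\dd^+_{\bar1}$ is $\dd^+$-invariant. It lies in $B$ by \eqref{l2}, since $\psi(X_{\bar0})=0$. By Lemma \ref{plus}, $X$ is odd and the $C_i$ are even.

Let $a\in C_1$, $b\in C_1\cup C_2$ and $x,y,z\in X$. We claim that
\begin{equation}\label{vt}
z(aD(xb,y))=(z(aD(x,y)))b.
\end{equation}
The differences of the two sides span a $\dd^+$-invariant subspace of $X$. The value of $\lambda$ on such a difference is $\lambda(z)\tau(aD(xb-\tau(b)x,y))$. This is zero by Lemma \ref{triv}, because $xb-\tau(b)x\in B$. So \eqref{vt} follows from Lemma \ref{plus}(a).

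Choose $a\in\kk_1$ such that $u=ad$ has $\tau(u)\neq0$. By Lemma \ref{psi}, $u$ is invertible in $C_1$. Identity \eqref{vt} with $x=y=v$ shows that each $b\in C_2$ acts on $X$ as some element of $C_1$. By Lemma \ref{plus}(b), $C_2=Fe_2$.

For $z\in X$ we have $zd=2[z,v]v\in vC_1$. Hence $zu=(za)d-(zd)a\in vC_1$. So $X=vC_1$, and $X$ is a free $C_1$-module by Lemma \ref{plus}(c). As in Lemma \ref{iso}, $[X,X]_2=0$. Thus $C_1+X$ is an ideal of codimension one in $J^\sharp$, and it equals $J$.

Write $f'=fd$ for $f\in C_1$, so that $[vf,v]=\frac12f'$. For $f,g\in C_1$, identity \eqref{vt} gives $fD(vg,v)=\frac12f'g$. The left side equals $\frac14(fg)'+[vf,vg]$. Hence $[vf,vg]=\frac14(f'g-fg')$. The elements $fx:=2vf$ therefore multiply as in Example 5. \ctd

\begin{lem}\label{ck}
If $Y_1\neq0$, then $J$ is a Cheng--Kac superalgebra.
\end{lem}
\prf By Lemma \ref{iso}, $V$ is even of dimension 3. Lift an orthonormal basis to elements $s_1=s,s_2,s_3$ with $s_is_j=\delta_{ij}$. To construct $s_j$, project a preimage $u$ to the common kernel of the preceding $R(s_i)$ and multiply it by $(u^2)^{-1/2}$, which exists by Lemma \ref{psi}. The span of $1$ and the $s_i$ has no homomorphism onto $F$, so $J=J^\sharp$.

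Put $R_i=R(s_i)$. These operators satisfy \eqref{meson}. Replace $v$ by $v(1-R_2^2)(1-R_3^2)$. Then $\lambda(v)=1$, $vs_i=0$ for all $i$, and $Y_1$ is unchanged. The derivation $d=R(v)^2$ commutes with $R(v)$ and with the $R_i$. Define
$$\sigma_i(u)=\tau(us_i),\qquad\eta_i(u)=\sigma_i(uv).$$
From \eqref{l1} and Lemma \ref{psi} we obtain
\begin{gather}
\lambda(us_j)=0,\qquad\tau(us_j)=\sigma_j(u),\qquad\sigma_i(us_j)=\delta_{ij}\tau(u),\label{a1}\\
\lambda(uv)=\tau(u),\quad\tau(uv)=\lambda(ud),\quad\sigma_i(uv)=\eta_i(u),\quad\eta_i(uv)=\sigma_i(ud).\label{a2}
\end{gather}
Since $V_{\bar1}=0$, the form $\la\,,\ra$ vanishes on $M\cap B$. Hence
\begin{equation}\label{a3}
\tau(uy)=\tau(u)\tau(y)+\sum_i\sigma_i(u)\sigma_i(y)+\lambda(ud)\lambda(y)-\lambda(u)\lambda(yd).
\end{equation}

Next we compute $\eta_i(us_j)$ for $u\in M$. Applying $\tau$ to $(s_is_j)D(u,v)=0$ gives $\eta_i(us_j)=-\eta_j(us_i)$. For $j\neq i$, the automorphism $U(s_j)$ preserves $\tau$ and changes the signs of $v$ and $s_i$. This gives $\eta_i(uR_j^2)=\eta_i(u)$.

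The odd element $a=u(R_1+R_1^2)$ lies in $\kk_1$, and $\psi(av)=\sum\eta_i(a)\bar s_i$ lies on the isotropic line $Y_1$. So there is $\kappa$ with $\kappa^2=-1$ such that, for all $u\in M$,
$$\eta_3(us_1)+\eta_3(u)=\kappa\eta_2(us_1)+\kappa\eta_2(u).$$
Replace $u$ by $uR_2^2$ and use $R_2^2R_1=R_1-R_1R_2^2$. This gives $\eta_3(u)=\kappa\eta_2(us_1)$, and therefore $\eta_3(us_1)=\kappa\eta_2(u)$. Rewrite the last equality as $-\eta_1(us_3)=\kappa\eta_2(u)$ and replace $u$ by $us_3$. We get $\eta_2(us_3)=\kappa\eta_1(u)$. Altogether,
\begin{equation}\label{a4}
\eta_i(us_j)=\kappa\sum_k\varepsilon_{ijk}\eta_k(u).
\end{equation}
Changing the sign of $s_3$ if necessary, we may assume that $\kappa=-\sqrt{-1}$.

Let $H$ be the algebra of formal divided power series $\sum_{k\geq0}\alpha_kt^{(k)}$, with the derivation $\partial:t^{(k)}\mapsto t^{(k-1)}$. For a functional $f$ on $J$ put $\tilde f(u)=\sum_kf(ud^k)t^{(k)}$. Define
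$$\theta:J\to JCK(H,\partial),\qquad\theta(u)=\tilde\tau(u)+\sum_i\tilde\sigma_i(u)w_i+\tilde\lambda(u)x+\sum_i\tilde\eta_i(u)x_i.$$
Comparing \eqref{a1}, \eqref{a2} and \eqref{a4} with Example 4, we find that
$$\theta(1)=1,\qquad\theta(us_j)=\theta(u)w_j,\qquad\theta(uv)=\theta(u)x.$$
So $\theta$ intertwines the derivations $R(v)^2$ and $D(s_j,v)$ with $R(x)^2$ and $D(w_j,x)$.

Let $Q$ be the span of the elements $\theta(uy)-\theta(u)\theta(y)$. It is invariant under $R(x)^2$ and the $D(w_j,x)$. By \eqref{l1} and \eqref{a3}, the coefficients of $1$ and of $x$ in any element of $Q$ have zero constant term. The operator $R(x)^2$ differentiates all coefficients, so these two coefficients are zero. An element of $Q$ thus has the form $\sum g_iw_i+\sum h_ix_i$. Its image under $D(w_j,x)$ has coefficient $g_j$ at $x$ and $-h_j$ at $1$. Hence $Q=0$, and $\theta$ is an embedding.

The subalgebra $\theta(J)$ contains $1$, $x$ and the $w_i$. Decomposing it under the projections $R(w_i)^2$, which commute, we get
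$$\theta(J)=Z+\sum_iZw_i+Z_1x+\sum_iZ_2x_i,\qquad Z,Z_1,Z_2\subseteq H.$$
The multiplication table shows that $Z$ is a $\partial$-invariant unital subalgebra, and that $Z\subseteq Z_1$, $ZZ_2\subseteq Z_2$ and $Z_1Z_2\subseteq Z$. In particular $Z_2$ is an ideal of $Z$. As $Y_1\neq0$, some $\eta_i$ is nonzero. So $Z_2$ contains a series $h$ with nonzero constant term, and $h^p$ is a nonzero scalar. Hence $Z_2=Z=Z_1$, and $J\cong JCK(Z,\partial)$. \ctd

\medskip
{\bf\underline{Proof of Theorem 5.}}\\[2mm]
Lemma \ref{kan} covers the case $P\neq F1$. Let $P=F1$. Lemma \ref{v0} covers the case $V_{\bar0}=0$. In the remaining case, replacing $s$ by $-s$ exchanges the indices 1 and 2. If some $Y_i$ is nonzero, apply Lemma \ref{ck}. Otherwise apply Lemmas \ref{triv} and \ref{kap}. A superform that arises is nondegenerate, because $J$ is simple. \ctd

\section{Proof of Theorem 1}

Suppose that $J$ is not of type I or II. Choose an algebraically closed field $K\supseteq F$ with $card\,K>\dim_FJ$. By Theorems 3 and 4, $M\otimes K$ has a subbimodule of codimension one. Let $\lambda$ and $\tau$ be the corresponding $K$-valued functionals.

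By Lemma \ref{psi}, each $a\in A$ is algebraic over $K$, and hence over $F$. By (F5), the operator $R(a)$ is algebraic over $F$. The scalar $\tau(a)$ is a root of its minimal polynomial, so $\tau(a)\in F$.

Choose an $F$-linear map $f:K\to F$ such that $\lambda_0(x)=f(\lambda(x))$ is not identically zero on $M$. Then $\lambda_0(xa)=\lambda_0(x)\tau(a)$. So $\ker\lambda_0$ is a subbimodule of codimension one in $M$. By Theorem 5, $J$ is of one of the types III--VI. \ctd

\end{document}
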